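\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Calk}{Calk}
\DeclareMathOperator{\Cone}{Cone}
\newcommand{\Ptop}{\Perf_{\mathrm{top}}(\widehat{\W}_\infty)}

\numberwithin{equation}{section}
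\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title{Contact Fukaya categories\\ of Weinstein fillable contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We extend Liu's contact Fukaya category from \(1\)-jet spaces to the boundary of a Weinstein manifold \(X\), and we compute it. Its objects are closed Legendrians, fillable or not, with finite dimensional modules over their Chekanov-Eliashberg algebras. We prove that it is Morita equivalent to Efimov's category of all perfect complexes on the formal punctured neighborhood of infinity of the wrapped Fukaya category of \(X\), and that it is split-generated by augmented links of spheres. Homological mirror symmetry for \(X\), with a smooth mirror, therefore implies homological mirror symmetry for the closed contact manifold \(\partial_\infty X\). Fillable Legendrians generate the Rabinowitz Fukaya category, which is in general strictly smaller.
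\end{abstract}

\tableofcontents

\section{Introduction}

The Lagrangians in a Weinstein manifold \(X\) are organized by its wrapped Fukaya category \(\W(X)\). This category is now computable in many cases, in large part through the work of Ganatra-Pardon-Shende \cite{GPS}, and homological mirror symmetry often identifies it with the derived category of an open algebraic variety \(U\).

The analogous theory for Legendrians began with one Legendrian at a time. Bourgeois-Chantraine \cite{BC} and Ng-Rutherford-Shende-Sivek-Zaslow \cite{NRSSZ} made the augmentations of a fixed Chekanov-Eliashberg algebra into a category. Recently Liu \cite{Liu} assembled all closed Legendrians of a \(1\)-jet space, with all their representations, into a \emph{contact Fukaya category} \(\V\), by localizing at continuation elements. Liu showed that for a closed orientable manifold \(M\), the category \(\V(J^1M)\) is that of finite dimensional local systems on \(M\), and computed the versions with subanalytic isotropic stops by microlocal sheaves.

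That computation rests on the fact that wrapping in \(J^1M\) comes to an end: one Legendrian eventually lies above the other. In a closed contact manifold wrapping never ends. Here the available computations concern Legendrians which bound Lagrangians. These form the Rabinowitz Fukaya category, and Ganatra-Gao-Venkatesh \cite{GGV}, proving a conjecture of Abouzaid, identified it with the \emph{algebraizable} part of a category introduced by Efimov \cite{Efimov}. Efimov's full category \(\Ptop\) is built algebraically from \(\W=\W(X)\). When \(\W\) is the derived category of a smooth variety \(U\), it consists of all perfect complexes on the formal punctured neighborhood of infinity \(\widehat U_\infty\). To our knowledge, its non-algebraizable objects have had no interpretation in terms of Legendrians.

In this paper we define the contact Fukaya category \(\V(Y)\) of the closed contact manifold \(Y=\partial_\infty X\), and show that it is the whole of Efimov's category. Throughout, \(X\) is any Weinstein manifold of dimension at least four with a choice of grading. An object of \(\V(Y)\) is a \emph{Legendrian brane}: a smooth closed Legendrian with a finite dimensional module over its Chekanov-Eliashberg algebra (Definition \ref{defn brane}). Morphisms are computed by the same formula as in \cite{Liu}.

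\begin{thm*}
(Theorem \ref{thm morphisms}) For Legendrian branes \(F,G\) and any cofinal positive wrapping \(G^{(i)}\) of \(G\),
\[H^*\V(F,G)=\varinjlim_i H^*\Hom(F,G^{(i)}).\]
\end{thm*}

For disjoint Legendrians, the groups on the right are bilinearized contact cohomology groups (Remark \ref{rem CE}). Our main result is the following.

\begin{thm*}
(Theorem \ref{main theorem}) There is a Morita equivalence
\[\V(Y)\cong\Ptop.\]
Every object is a direct summand of a link of Legendrian spheres with an augmentation.
\end{thm*}

Thus the wrapped contact cohomology of all Legendrian branes in \(Y\), with all its products, is determined by \(\W(X)\). No hypothesis is made on the Reeb dynamics of \(Y\). Combined with Efimov's results, this gives mirror symmetry for closed contact manifolds.

\begin{thm*}
(Corollaries \ref{cor HMS} and \ref{cor fillable}) Work over a field of characteristic zero. If \(\W(X)\) is Morita equivalent to \(\Perf(U)\) for a smooth variety \(U\), then there is a Morita equivalence
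\[\V(Y)\cong\Perf(\widehat U_\infty).\]
The branes induced by exact Lagrangian fillings split-generate exactly the algebraizable objects. For \(Y=S^*T^n\) with \(n\geq3\), they do not split-generate \(\V(Y)\).
\end{thm*}

Here is an outline of the proof. A brane on \(\Lambda\) determines a module over the Fukaya category of \(X\) stopped at \(\Lambda\). The value of this module on a Lagrangian changes by a finite dimensional complex when the Lagrangian crosses \(\Lambda\). Modulo finite dimensional complexes it is therefore a module over \(\W(X)\), and this defines the functor to \(\Ptop\). To compute morphisms, we wrap a brane around an open book. Each time it passes a page, the continuation morphism factors through a module supported on the core of that page. So the whole wrapping can be replaced by a sequence of modules over one smooth category, where a compactness argument applies. The core of a page also carries generators of \(\Ptop\), but it is singular. To replace it by smooth Legendrians, we attach handles to the page along a positive loop of its attaching link. This creates a cycle of Lagrangian spheres which split-generate the relevant modules.

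Several ideas are borrowed. The definition of \(\V\) follows \cite{Liu}. Describing a left adjoint as a colimit of wrappings comes from \cite{GPS} and, for sheaves, from Kuo \cite{Kuo}. Split-generation by iterated twists is Seidel's method \cite{Seidel}. Among related work, Kuwagaki-Shende \cite{KS} compute morphisms between algebraizable objects by adjoints, Gao \cite{Gao} treats the algebraizable part of the unpunctured formal neighborhood, and Legout \cite{Legout} constructs a Rabinowitz type category in contactizations.

Two points about scope should be made. First, \(\V(Y)\) depends on the filling \(X\), as do the Chekanov-Eliashberg algebras over a field from which it is built. Second, our model for the Chekanov-Eliashberg algebra is the endomorphism algebra of linking disks, and all holomorphic curve theory enters through \cite{GPS}. The comparison with Reeb chord counts \cite{EL,AE} is used only to interpret the results.

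Section \ref{section preliminaries} collects what we need about stops and about Efimov's category. Section \ref{section category} defines \(\V(Y)\), and Section \ref{section open book} computes its morphisms. Section \ref{section generation} proves the main theorem, and Section \ref{section applications} contains the applications.

\section{Preliminaries}\label{section preliminaries}

Fix a field \(\F\) and a Weinstein manifold \(X\) of dimension \(2n\geq4\), with a trivialization of the square of its canonical bundle. Put \(Y=\partial_\infty X\). Lagrangians are exact, cylindrical at infinity, graded and spin.

Morphism spaces, tensor products and colimits are derived. A complex is \emph{finite} if its total cohomology is finite dimensional. A \emph{module} over a category \(\cC\) is a covariant functor to complexes, and it is \emph{proper} if its values are finite. We write \(h_L=\cC(L,-)\). We use two standard facts. Over a smooth category, proper modules are perfect. If \(E\) is a direct summand of an object of a full triangulated subcategory, then \(E\oplus E[1]\) lies in that subcategory.

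\subsection{Stops}\label{section stops}

A Weinstein hypersurface \((P,\lambda)\subset Y\) has, after rescaling \(\lambda\), a collar \(P\times[-1,1]\) with contact form \(dz+\lambda\). Write \(\widehat P\) for its completion and \(Z_t\) for its Liouville flow. The \emph{contraction}
\[c_t(x,z)=(Z_{-t}x,e^{-t}z)\]
is the contact flow on \(\widehat P\times\R\) with Hamiltonian \(-z\). It is positive where \(z<0\), and it moves every compact set toward the core of \(P\times0\).

In this paper a \emph{stop} is the core of a Weinstein hypersurface whose cocores are properly embedded. Closed Legendrians are stops, and so are disjoint unions of stops. Let \(\W_\f\) be the partially wrapped Fukaya category of \((X,\f)\), let \(\M_\f\) be its category of modules, and put \(\W=\W_\emptyset\). We use the following results of \cite{GPS}.

\begin{enumerate}
\item[(W1)] (Section 2.) A positive isotopy from \(L\) to \(L^w\) gives a morphism \(L^w\to L\) in \(\W_\f\), which is invertible if the isotopy avoids \(\f\). The group \(H^*\W_\f(L,K)\) is the colimit of Floer cohomology over a cofinal positive wrapping of \(L\), or a cofinal negative wrapping of \(K\), in \(Y\setminus\f\). A wrapping is cofinal if its boundary follows a complete Reeb flow on \(Y\setminus\f\), or eventually leaves every compact subset of \(Y\setminus\f\).

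\item[(W2)] (Theorem 1.20.) The categories \(\W_\f\) are functorial under removal of stops. For \(\f\subset\g\), the functor \(\W_\g\to\W_\f\) is the quotient by the linking disks of \(\g\setminus\f\).

\item[(W3)] (Theorem 1.13, Corollary 1.19.) The category \(\W_\f\) is smooth. For a Weinstein domain \(P\), the category \(\W(P)\) is smooth and is generated by the cocores.

\item[(W4)] (Theorem 1.5, Section 8.) Let \(\f\) be the core of \(P\), and let \(\g\) be a stop disjoint from \(P\times[-\delta,\delta]\). The product with a small arc defines a functor \(O:\W(P)\to\W_{\f\cup\g}\), which sends cocores to the linking disks of \(\f\). The Lagrangians \(OD\) have boundary in \(P\times[-\delta,\delta]\). If \(\Sigma\) is closed, the boundary of \(O\Sigma\) consists of two Legendrian lifts of a Liouville rescaling of \(\Sigma\), one on each side of \(P\). If \(\g=\f\times1\), then \(O\) is fully faithful.

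\item[(W5)] (Proof of Theorem 1.13.) Suppose a closed Lagrangian \(\Sigma\subset P\) meets the core transversely, at points of top cells where a primitive of \(\lambda|_\Sigma\) takes distinct values. Then \(\Sigma\) has a finite filtration whose graded pieces are shifts of the cocores at these points, ordered by the values of the primitive.
\end{enumerate}

The order in (W5) arises as follows. One translates one end of \(O\Sigma\) through the core, and each crossing contributes a wrapping exact triangle \cite[Theorem 1.10]{GPS}.

By (W2), for \(\f\subset\g\) we may regard \(\M_\f\) as the full subcategory of \(\M_\g\) consisting of the modules which vanish on the linking disks of \(\g\setminus\f\). Properness of a module does not depend on the stop over which it is regarded. We write \(\ell_\f\) for the left adjoint of the inclusion. It is unchanged when \(\g\) is enlarged.

\begin{lem}\label{lem adjoint}
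Let \(\f\subset\g\) and \(F\in\M_\g\). Let \(K=K_0\to K_1\to\cdots\) be a cofinal negative wrapping in \(Y\setminus\f\), with each \(K_i\) disjoint from \(\g\) at infinity. Then
\[H^*(\ell_\f F)(K)=\varinjlim_i H^*F(K_i).\]
\end{lem}

\begin{proof}
We have \((\ell_\f F)(K)=\W_\f(-,K)\otimes_{\W_\g}F\). So it suffices to show that the natural map \(\varinjlim_i\W_\g(L,K_i)\to\W_\f(L,K)\) is a quasi-isomorphism for every \(L\). Let \(L^w\) run over a cofinal positive wrapping in \(Y\setminus\g\). By (W1),
\[\varinjlim_i\varinjlim_w HF(L^w,K_i)=\varinjlim_w H^*\W_\f(L^w,K)=H^*\W_\f(L,K).\qedhere\]
\end{proof}

\subsection{Calkin modules}

We recall the construction of \cite[Section 4]{Efimov}. The Calkin category \(\Calk\) is the quotient of complexes by finite complexes. Its morphisms are
\[\Calk(V,V')=\Hom_\F(V,V')/(V^*\otimes V').\]
Let \(\cC\) be smooth, and let \(E\in\Fun(\cC,\Calk)\). The tensor product of the bimodule \(\cC(a,-)\otimes\cC(-,b)\) with \(E\) is \(h_a\otimes E(b)\), which is well-defined modulo perfect modules. This operation extends to perfect bimodules. Applying it to the diagonal gives an object \(\kappa(E)\) in the idempotent completion of \(\Mod\cC/\Perf\cC\).

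\begin{defn}[Efimov]
The category \(\Ptop\) is the kernel of \(\kappa\) in \(\Fun(\W,\Calk)\). An object is \emph{algebraizable} if it is split-generated by the images of the modules \(h_L\).
\end{defn}

Efimov works with contravariant functors, so in his notation this is the category attached to \(\W^{\mathrm{op}}\). We use covariant functors so that branes are wrapped in the same direction as in \cite{Liu}.

Call \(F\in\M_\f\) \emph{microfinite} if its values on the linking disks of \(\f\) are finite. The composition of such an \(F\) with the projection to \(\Calk\) kills the linking disks. By (W2) it descends to an object
\[\overline F\in\Fun(\W,\Calk).\]
The restriction \(\Fun(\W,\Calk)\to\Fun(\W_\f,\Calk)\) is fully faithful. Hence \(F\mapsto\overline F\) is an exact functor, compatible with enlarging \(\f\). It kills proper modules.

\begin{lem}\label{lem kappa}
If \(F\) is microfinite, then \(\kappa(\overline F)\) is the class of \(\ell_\emptyset F\).
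\end{lem}

\begin{proof}
Let \(Q\) be a perfect \(\W_\f\)-bimodule. The tensor product of the induced \(\W\)-bimodule with \(\overline F\) is the class of \(\ell_\emptyset(Q\otimes_{\W_\f}F)\), since this holds naturally for representable \(Q\). As \(\W\) is a quotient of \(\W_\f\), the diagonal of \(\W_\f\) induces the diagonal of \(\W\).
\end{proof}

\begin{lem}\label{lem limit}
Let \(F\) and \(H_1\to H_2\to\cdots\) be microfinite objects of \(\M_\f\). Suppose that the morphisms have proper cones and that \(\varinjlim H_i=0\). Then
\[\varinjlim_i H^*\Hom(F,H_i)\cong H^*\Hom(\overline F,\overline H_1).\]
\end{lem}

\begin{proof}
Morphisms of functors are Hochschild cochains, so there are exact triangles
\[C^*(\W_\f,F^*\otimes H_i)\to\Hom(F,H_i)\to\Hom(\overline F,\overline H_i).\]
The third term does not depend on \(i\). Since \(\W_\f\) is smooth, Hochschild cochains commute with colimits of bimodules. So the colimit of the first term vanishes.
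\end{proof}

The next lemma is a part of the main theorem of \cite{Efimov}, in the form we need.

\begin{lem}\label{lem lift}
Suppose that \(\W_\f\) is proper. Then every \(E\in\Ptop\) is a summand of \(\overline F\), for some microfinite \(F\in\M_\f\) with \(\ell_\emptyset F=0\).
\end{lem}

\begin{proof}
Perfect \(\W_\f\)-modules are proper, so there is a functor \(\M_\f/\Perf\W_\f\to\Fun(\W_\f,\Calk)\). By smoothness, both sides are split-generated by the objects \(h_a\otimes V\), where \(V\) is any complex. On both sides the morphisms from \(h_a\otimes V\) to a module \(G\) are \(\Calk(V,G(a))\). So the functor is a Morita equivalence.

It follows that \(E\oplus E[1]\) is the image of some \(G\in\M_\f\). This module is microfinite, because \(E\) kills the linking disks. By Lemma \ref{lem kappa}, \(\ell_\emptyset G\) is perfect. Neeman's localization theorem \cite[Theorem 2.1]{Neeman} then gives a perfect \(\W_\f\)-module \(Q\) and a morphism \(Q\to G\oplus G[1]\) which \(\ell_\emptyset\) sends to an isomorphism. Its cone \(F\) has the required properties, since \(Q\) is proper.
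\end{proof}

\section{Contact Fukaya categories}\label{section category}

In this section we define branes and their continuation morphisms, and then localize.

\subsection{Legendrian branes}

Fix a countable family \(\cL\) of pairwise disjoint, connected, closed Legendrians in \(Y\) which is \(C^\infty\)-dense among connected closed Legendrians. Such a family exists by general position. A \emph{link} is a finite union of members of \(\cL\). For a link \(\Lambda\), let \(\mathcal A_\Lambda\subset\W_\Lambda\) be the full subcategory with one linking disk for each component.

\begin{defn}\label{defn brane}
A \emph{Legendrian brane} is a link \(\Lambda\) together with a proper module over \(\mathcal A_\Lambda\). The module is an \emph{augmentation} if its value on each linking disk has one dimensional cohomology.
\end{defn}

Induction from \(\mathcal A_\Lambda\) to \(\W_\Lambda\) is fully faithful. By (W2), its image is the kernel of \(\ell_\emptyset\). We will therefore identify branes on \(\Lambda\) with \emph{microfinite modules \(F\in\M_\Lambda\) such that \(\ell_\emptyset F=0\)}. If \(\Lambda\subset\Lambda'\), the inclusion \(\M_\Lambda\subset\M_{\Lambda'}\) extends a brane by zero on the new components. Taking the union over all links gives a pretriangulated category \(\B(Y)\), the \emph{unwrapped category of branes}.

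\begin{rem}\label{rem CE}
By the surgery isomorphism of Ekholm-Lekili and Asplund-Ekholm \cite{EL,AE}, \(\mathcal A_\Lambda\) is the Chekanov-Eliashberg algebra of \(\Lambda\), with coefficients in chains on the based loop space and with disks anchored in \(X\). That algebra is freely generated over its coefficients by the Reeb chords. So for branes \(F,G\) on disjoint links, \(\Hom(F,G)\) is the complex dual to the chords between the two links. This is the bilinearized complex of \cite{BC,Liu}.
\end{rem}

\subsection{Continuation morphisms}

We define continuation morphisms as units of the adjunctions \(\ell_\g\). The following notion ensures that these behave well.

\begin{defn}
Let \(\g\) be a stop and \(A\subset Y\setminus\g\) a compact set. A \emph{funnel} from \(A\) to \(\g\) is a compact set \(B\supset A\cup\g\) for which there is a complete Reeb flow \(\phi_t\) on \(Y\setminus\g\) such that:
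\begin{enumerate}
\item \(\phi_t(B\setminus\g)\subset B\) for \(t\geq0\);
\item \(\phi_t(B\setminus\g)\) misses any given compact subset of \(Y\setminus\g\) when \(t\) is large.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem funnel}
Let \(B\) be a funnel from a stop \(\f\) to a stop \(\g\), and let \(F\in\M_\f\) be microfinite.
\begin{enumerate}
\item The unit \(F\to\ell_\g F\) has proper cone. In particular \(\ell_\g F\) is microfinite.
\item If \(\h\) is a stop disjoint from \(B\) and \(G\in\M_{\g\cup\h}\), then \(\Hom(\ell_\g F,G)\to\Hom(F,G)\) is a quasi-isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
Let \(N\) be the cone of the unit. Given a Lagrangian \(K\), wrap it by \(\phi_{-t}\) to get \(K_t\). This wrapping is cofinal in \(Y\setminus\g\). There is a time \(T\) after which \(\partial K_t\) avoids \(B\), and hence \(\f\). By Lemma \ref{lem adjoint}, \((\ell_\g F)(K)\cong F(K_T)\). The cone of \(K\to K_T\) vanishes in \(\W_\g\), so it is split-generated by linking disks of \(\f\). Therefore \(N(K)\) is finite, which proves (1). If \(\partial K\) is disjoint from \(B\) we may take \(T=0\), and then \(N(K)=0\).

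For (2) it suffices to show that \(\ell_{\g\cup\h}N=0\). Multiply the contact Hamiltonian of \(\phi_t\) by a smooth nonnegative function which vanishes exactly on \(\h\) and equals \(1\) outside a small neighborhood of \(\h\). This gives a complete Reeb flow on \(Y\setminus(\g\cup\h)\), with the same forward orbits on \(B\setminus\g\). Its negative flow therefore moves the boundary of any Lagrangian off \(B\) for all large times. Now apply Lemma \ref{lem adjoint} to \(N\).
\end{proof}

A pair of links \(\Lambda\rightsquigarrow\Lambda'\) is a \emph{step} if, in some standard neighborhood of \(\Lambda\), we have \(\Lambda'=j^1u\) for a positive function \(u\), and the neighborhood contains the \emph{band} \(\bigcup_{s\in[0,1]}j^1(su)\). The band is a funnel from \(\Lambda\) to \(\Lambda'\). Indeed, after a contactomorphism of \(J^1\Lambda\) we may assume \(u=1\). The Hamiltonian \((1-z)^2+|p|^2\) then generates the flow \(\dot z=(1-z)^2\) on the band, and we extend it by any positive function.

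For a brane \(F\) on \(\Lambda\), Lemma \ref{lem funnel} shows that \(\ell_{\Lambda'}F\) is a brane on \(\Lambda'\). Since \(\cL\) is dense, a positive isotopy between links can be finely subdivided and perturbed into a chain of steps \(\Lambda_0\rightsquigarrow\cdots\rightsquigarrow\Lambda_r\).

\begin{defn}
The \emph{continuation morphism} of a brane \(F\) along this isotopy is the composition of units \(F\to\ell_{\Lambda_r}\cdots\ell_{\Lambda_1}F\).
\end{defn}

\begin{lem}\label{lem homotopy}
Up to isomorphism under \(F\), the continuation morphism depends only on the deformation class of the positive isotopy with fixed endpoints.
\end{lem}

\begin{proof}
Consider three consecutive links \(\Lambda,\Lambda',\Lambda''\) in a fine chain. They are the \(1\)-jets of functions \(u<u'<u''\) in a common standard neighborhood, so the band of the first step misses \(\Lambda''\). By Lemma \ref{lem funnel}(2), \(\ell_{\Lambda''}G\to\ell_{\Lambda''}\ell_{\Lambda'}G\) is an isomorphism for every brane \(G\) on \(\Lambda\). So a link can be inserted into a fine chain, or deleted from it. Two fine subdivisions of an isotopy are related by such moves. So are subdivisions of two sufficiently close isotopies, since we may choose alternating subdivision times and merge the two chains. Finally, a deformation can be broken up into small ones.
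\end{proof}

\subsection{The wrapped category}

\begin{defn}
The \emph{contact Fukaya category} \(\V(Y)\) is the localization of \(\B(Y)\) at the continuation morphisms, that is, its quotient by their cones.
\end{defn}

These cones are proper. By Lemma \ref{lem kappa}, the assignment \(F\mapsto\overline F\) therefore defines a functor
\[\Phi:\V(Y)\to\Ptop.\]
We will prove that \(\Phi\) is a Morita equivalence. In particular, the Morita class of \(\V(Y)\) does not depend on \(\cL\).

\section{Wrapping around an open book}\label{section open book}

\subsection{The core of a page}

By Giroux-Pardon \cite{GP}, \(X\) is deformation equivalent to the total space of a Lefschetz fibration with Weinstein fiber. So \(Y\) is supported by an open book with a Weinstein page \(P\). After a Weinstein homotopy, \(P\) is obtained from a subcritical domain by attaching critical handles along a Legendrian link. We fix such an open book, and write \(\p\) for the core of one page.

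We recall two standard features of this model. First, the complement of the closed page (binding included) is
\[\Omega=\{(x,z)\in\widehat P\times\R:-\tau(x)<z<0\},\]
with contact form \(dz+\lambda\). Here the return time \(\tau\) is locally constant outside a compact set, and may be increased by any constant. We take the constant so large that the collar \(P\times[-1,1]\) is embedded and \(c_t(\Omega)\subset\Omega\) for \(t\geq0\). Second, the closed page is itself a Liouville hypersurface with core \(\p\). Cutting off the contraction of its collar gives a contact isotopy of \(Y\) which preserves \(\p\) and shrinks the closed page into any neighborhood of \(\p\). The inverse isotopy moves any compact subset of \(Y\setminus\p\) into \(\Omega\).

\begin{lem}\label{lem page}
Let \(U_-=\operatorname{int}P\times(-\frac12,0)\).
\begin{enumerate}
\item The category \(\W_\p\) is proper.
\item Every closed Legendrian in \(Y\) has a positive isotopy into \(U_-\).
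\item Every compact set \(A\subset U_-\) has a funnel to \(\p\) contained in \(U_-\cup\p\).
\end{enumerate}
\end{lem}

\begin{proof}
(1) Given a Lagrangian \(L\), isotope its boundary into \(\Omega\) in the complement of \(\p\), and then apply \(c_t\). This is a positive wrapping whose boundary converges to \(\p\), so it is cofinal. After a finite time it no longer meets the boundary of a given Lagrangian \(K\). So \(H^*\W_\p(L,K)\) is a single Floer cohomology group.

(2) A closed Legendrian \(\Lambda\) misses \(\p\) after a perturbation. So it is isotopic to a Legendrian \(\Lambda_0\subset U_-\). Translate \(\Lambda_0\) upward by \(\frac12\), through the page. The result lies in \(\Omega\), and the contraction of \(\Omega\) carries it positively back into \(U_-\). Repeat this many times and smooth the resulting path. Each translation contributes a definite amount of positivity. So for a fixed contact form \(\alpha\) and arbitrarily large \(T\), we get an isotopy \(\Lambda_t\), \(t\in[0,T]\), with \(\alpha(\partial_t\Lambda_t)\geq1\) and \(\Lambda_T\subset U_-\). Choose a contact isotopy \(\chi_s\) with \(\chi_0=\mathrm{id}\) and \(\chi_1(\Lambda_0)=\Lambda\). For large \(T\), the isotopy \(\chi_{1-t/T}(\Lambda_t)\) from \(\Lambda\) to \(\Lambda_T\) is positive.

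(3) Let \(B=\p\cup\bigcup_{t\geq0}c_t(A)\). The flow \(c_t\) acts freely and properly on \((\widehat P\times\R)\setminus\p\), with compact quotient. Using a partition of unity on the quotient, choose a \(c_t\)-invariant positive contact vector field which agrees with the generator of \(c_t\) near the orbit of \(A\). It is complete, because the quotient is compact. Keep its Hamiltonian near \(B\), and extend it positively to the rest of \(Y\setminus\p\).
\end{proof}

\subsection{Morphisms}

\begin{thm}\label{thm morphisms}
The functor \(\Phi\) is fully faithful. For branes \(F,G\) and any cofinal positive wrapping \(G=G^{(0)}\to G^{(1)}\to\cdots\),
\[H^*\V(F,G)=\varinjlim_iH^*\Hom(F,G^{(i)}).\]
\end{thm}

\begin{proof}
Choose two images \(\p_0,\p_1\) of \(\p\) under contact isotopies, disjoint from each other and from all members of \(\cL\). This is possible by general position. Lemma \ref{lem page} holds for each of them, in its own collar. Let \(\p_i\) depend only on the parity of \(i\).

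We construct a particular wrapping of \(G\). Put \(G_0=G\), and suppose that \(G_{i-1}\) is given. By Lemma \ref{lem page}(2), continue it to a brane \(G'_i\) on a link in the lower half \(U_-\) of the collar of \(\p_i\). Then translate this link upward by \(\frac12\), up to a small perturbation. This gives a brane \(G_i\) on a link in the upper half of the collar.

Put \(H_i=\ell_{\p_i}G'_i\). By Lemma \ref{lem page}(3), there is a funnel from the link of \(G'_i\) to \(\p_i\) which misses the link of \(G_i\). By Lemma \ref{lem funnel}(2), the continuation morphism \(G'_i\to G_i\) factors through \(H_i\). We obtain a sequence
\[G\to G'_1\to H_1\to G_1\to G'_2\to H_2\to G_2\to\cdots.\]
All of its cones are proper, by Lemma \ref{lem funnel}(1) and the octahedral axiom.

Consider \(H=\varinjlim H_i\) in \(\M_{\p_0\cup\p_1}\). The even terms vanish on the linking disks of \(\p_1\), and the odd terms vanish on those of \(\p_0\). So \(H\in\M_\emptyset\). On the other hand \(\ell_\emptyset H_i=\ell_\emptyset G'_i=0\). Hence \(H=\ell_\emptyset H=0\). If \(F\) is a brane on \(\Lambda\), we can apply Lemma \ref{lem limit} with the stop \(\Lambda\cup\p_0\cup\p_1\). It gives
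\begin{equation}\label{eq morphisms}
\varinjlim_iH^*\Hom(F,G_i)=\varinjlim_iH^*\Hom(F,H_i)\cong H^*\Hom(\overline F,\overline G).
\end{equation}

Let \(\mathcal N\subset\B(Y)\) be the subcategory generated by the cones of continuation morphisms. Its objects are proper, so \eqref{eq morphisms} vanishes for \(F\in\mathcal N\). We now use a standard property of quotients. If a sequence \(G\to G_1\to\cdots\) has cones in \(\mathcal N\), and \(\varinjlim H^*\Hom(K,G_i)=0\) for all \(K\in\mathcal N\), then \(\varinjlim H^*\Hom(F,G_i)\) computes the morphisms from \(F\) to \(G\) in the quotient. So \eqref{eq morphisms} says that \(\Phi\) is fully faithful.

Finally, let \(G^{(i)}\) be any cofinal wrapping, and consider a morphism \(K\to G^{(i)}\) with \(K\in\mathcal N\). By \eqref{eq morphisms} for \(G^{(i)}\), it is killed by the continuation along some positive isotopy. By cofinality and Lemma \ref{lem homotopy}, the morphism \(G^{(i)}\to G^{(j)}\) factors through that continuation for large \(j\). So the same property of quotients applies to the sequence \(G^{(i)}\).
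\end{proof}

\section{Generation by Legendrian spheres}\label{section generation}

By Lemmas \ref{lem lift} and \ref{lem page}(1), the category \(\Ptop\) is split-generated by modules supported on the singular stop \(\p\). In this section we replace them by branes on smooth links.

\subsection{Enlarging the page}

\begin{lem}\label{lem handle}
Let \(P\subset Y\) be a Weinstein hypersurface. Let \(D\subset P\) be a Lagrangian disk with Legendrian boundary, such that \(\lambda|_D\) has a primitive vanishing near \(\partial D\). Attach a critical handle to \(P\) along \(\partial D\). The result embeds in \(Y\) as a Weinstein hypersurface, by an embedding which extends the given one near the core of \(P\). The sphere formed by \(D\) and the core of the handle has Maslov class zero.
\end{lem}

\begin{proof}
By contracting, we may work in \(\widehat P\times\R\). Outside \(P\times\R\) the contact form is \(dz+r\beta\), where \(r\geq1\) and \(\beta=\lambda|_{\partial P}\). Let \(\rho_t\) be the Reeb flow of \(\beta\). Choose a path \((r,t,z)(s)\) with \(dz=-r\,dt\), embedded in the \((r,z)\)-plane, as follows. It starts at \((1,0,0)\) moving outward, turns around while \(t\) decreases to \(-\eta\), and ends at \((1,-\eta,c)\) moving inward. Then \(c>0\), and the points \((\rho_{t(s)}x,r(s),z(s))\) with \(x\in\partial D\) form a Legendrian cylinder.

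The sphere \(\rho_{-\eta}(\partial D)\) bounds a Hamiltonian pushoff of \(D\). After shrinking this disk by the Liouville flow, its primitive is smaller than \(c\) in absolute value. Its Legendrian lift with boundary at height \(c\) then misses \(P\times0\). Together with the cylinder, it forms a Legendrian disk \(D'\) which meets \(P\times0\) exactly along \(\partial D\), and is cylindrical there.

Apply the Legendrian neighborhood theorem to \(D'\), relative to a neighborhood of its boundary. It identifies a neighborhood of \((P\times0)\cup D'\) with a neighborhood of the union of \(P\) and the core of the handle, in the contactization of the enlarged domain. Contracting the enlarged domain into this neighborhood gives the embedding. The new sphere lifts to two parallel copies of \(D\) joined along a cusp. This is a standard unknot, so its Maslov class vanishes.
\end{proof}

\begin{prop}\label{prop spheres}
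One can attach critical handles to the page \(P\) to obtain a Weinstein hypersurface \(Q\subset Y\), with core \(\q\supset\p\), having the following property. Every proper \(\W(Q)\)-module which vanishes on the cocores of the new handles is split-generated by modules \(h_\Sigma\), where \(\Sigma\subset Q\) are embedded Lagrangian spheres.
\end{prop}

\begin{proof}
\emph{Step 1: the handles.} Let \(P\) be obtained from the subcritical domain \(S\) by attaching handles along the spheres \(\Gamma^a\) of a link \(\Gamma\subset\partial S\). By Cieliebak's splitting theorem \cite[Theorem 14.16]{CE}, \(\widehat S\) is deformation equivalent to a product with \(\C\). So \(\partial S\) has an open book with trivial monodromy, and rotation of \(\C\) gives a contact circle action which is positive away from the binding. As in Section \ref{section open book}, \(\Gamma\) can be isotoped off the binding. Conjugating the rotation, we obtain a positive loop of Legendrian embeddings based at \(\Gamma\).

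Subdivide and perturb this loop into pairwise disjoint links \(\Gamma_j\), \(j\in\Z/N\), with \(N\geq3\) and \(\Gamma_0=\Gamma\), so that each \(\Gamma_j\rightsquigarrow\Gamma_{j+1}\) is a step in \(\partial S\). Let \(Q\) be obtained by attaching handles to \(S\) along all the spheres \(\Gamma_j^a\). Write \(C_j^a\) for the cocores, and call \(j\) the \emph{layer} of \(C_j^a\).

\emph{Step 2: the spheres.} Over the band from \(\Gamma_j^a\) to \(\Gamma_{j+1}^a\), the collar of \(\partial S\) has coordinates \((x,z,r)\), with \(x\in\Gamma_j^a\), \(z\in[0,1]\) and \(\lambda=r\,dz\). Choose an arc in the \((z,r)\)-plane which goes inward along \(z=0\), crosses monotonically to \(z=1\), and returns to \(\partial S\). The product of \(\Gamma_j^a\) with this arc, together with the cores of the two handles, is an embedded exact Lagrangian sphere \(\Sigma_j^a\subset Q\). (If \(n=2\), then \(\Gamma_j^a\) is a pair of points, and we give the two arcs equal action.) It meets each of \(C_j^a\) and \(C_{j+1}^a\) transversely once, and meets no other cocore.

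Attach the handles in the order \(j=1,\dots,N-1\). At each stage, the part of \(\Sigma_{j-1}^a\) already present is a disk bounding \(\Gamma_j^a\). So Lemma \ref{lem handle} embeds \(Q\) in \(Y\), with \(\q\supset\p\).

The spheres \(\Sigma_j^a\) can be graded. This is automatic for \(n\geq3\). For \(n=2\) it follows from Lemma \ref{lem handle} when \(0\leq j\leq N-2\). So we may grade the core arcs successively by transport along the bands. After the whole loop, each end of an arc has made one full turn around a disk of \(S\). The gradings at its two ends have then changed by the same amount, so \(\Sigma_{N-1}^a\) can be graded as well.

\emph{Step 3: their cone decompositions.} The sphere \(\Sigma_j^a\) shares two disks with the core of \(Q\). Near each of them it is the graph of the differential of a function, constant on the disk and strictly monotone in the radial direction outside it. Replace this function by a nearby one with a single nondegenerate extremum, and then perturb generically. The resulting sphere meets the core in one point of the cell dual to \(C_j^a\), one point of the cell dual to \(C_{j+1}^a\), and finitely many points where the band crosses the links \(\Gamma_i\) with \(i\neq j,j+1\).

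The primitive of \(\lambda\) increases along the arc from \(z=0\) to \(z=1\). So the first of these points has the least value, and the second has the greatest. By (W5), \(C_j^a\) and \(C_{j+1}^a\) are the two extreme pieces of a filtration of \(\Sigma_j^a\), and which of them is the quotient does not depend on \(j\) or \(a\). The rest of the argument is symmetric under reversing the cyclic order of the layers. So we may assume that, up to shift, there are morphisms
\[x_j^a:\Sigma_j^a\to C_j^a\]
whose cones are generated by cocores of layers other than \(j\).

\emph{Step 4: twisting.} Say that a module \emph{lies in layer \(j\)} if it vanishes on the cocores of all other layers. Let \(\mu_j\) be a proper module in layer \(j\), and define
\[\mu_{j+1}=\Cone\Bigl(\bigoplus_a\mu_j(\Sigma_j^a)\otimes h_{\Sigma_j^a}\to\mu_j\Bigr).\]
This module is proper, and it vanishes on the cocores of layers other than \(j\) and \(j+1\). The group \(H^*h_{\Sigma_j^a}(C_j^b)\) is one dimensional for \(a=b\), and zero otherwise. Moreover \(x_j^b\) induces an isomorphism \(\mu_j(\Sigma_j^b)\to\mu_j(C_j^b)\). So the evaluation map is an isomorphism on \(C_j^b\), and \(\mu_{j+1}\) lies in layer \(j+1\).

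The module \(\mu_0\) in the statement lies in layer \(0\). Going around the cycle repeatedly gives an infinite sequence \(\mu_0\to\mu_1\to\cdots\). On each cocore, infinitely many of its terms vanish. So its colimit is zero, by (W3). Since \(\mu_0\) is proper, it is perfect, and hence \(\mu_0\to\mu_r\) is zero for some \(r\). Then \(\mu_0\) is a summand of the fiber of this morphism, which is generated by the modules \(h_{\Sigma_j^a}\).
\end{proof}

\subsection{Moving spheres off the core}

Fix a collar \(Q\times[-1,1]\) and \(\delta<1\), and let \(O\) be the functor of (W4). For a module \(F\) supported on \(\q\) and on links above height \(\delta\), write \(mF=F\circ O\). This is a \(\W(Q)\)-module, whose values on cocores are the values of \(F\) on the linking disks of \(\q\).

\begin{prop}\label{prop peel}
Let \(F\in\M_\q\) satisfy \(\ell_\emptyset F=0\). Suppose that \(mF\) is a finite iterated cone of shifts of modules \(h_\Sigma\), for embedded Lagrangian spheres \(\Sigma\subset Q\). Then \(\overline F\cong\Phi(F')\), where \(F'\) is an augmentation of a link of spheres.
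\end{prop}

\begin{proof}
By assumption there is a sequence \(mF=\nu_0\to\nu_1\to\cdots\to\nu_r=0\), with
\[\nu_i=\Cone(h_{\Sigma_i}[d_i]\to\nu_{i-1}).\]
Shrink the spheres by the Liouville flow, so that their Legendrian lifts have very small extent in \(z\). Translate the upper end of each \(O\Sigma_i\) vertically into \(Q\times(\delta,1)\), placing it entirely below the translates with smaller index. Let \(\Lambda_i\in\cL\) be a close approximation of this translate. Put
\[\g_i=\q\cup\Lambda_1\cup\cdots\cup\Lambda_i,\qquad K_i=h_{O\Sigma_i}\in\M_{\g_i}.\]

We describe a cofinal positive wrapping of \(O\Sigma_i\) in \(Y\setminus\g_i\). The lower end is contracted to \(\q\). The upper end is translated to just below \(\Lambda_i\), and then converges to \(\Lambda_i\) along a band. It does not meet \(\Lambda_i\) on the way, because \(\Sigma_i\) is embedded. The boundary of this wrapping converges to the stop, so \(K_i\) is proper. The wrapped Lagrangian meets a small linking disk of \(\Lambda_i\) once, and misses those of \(\Lambda_1,\dots,\Lambda_{i-1}\). So \(K_i\) has rank one on the former and vanishes on the latter. Also \(\ell_\emptyset K_i=0\), since \(O\Sigma_i\) is generated by linking disks.

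We claim that the natural morphism \(h_{\Sigma_i}\to mK_i\) is an isomorphism. Put \(\q^+=\q\times1\), and consider
\[\W_{\g_i}\longleftarrow\W_{\g_i\cup\q^+}\longrightarrow\W_{\q\cup\q^+}.\]
The wrapping above is cofinal for the first two stops. For the third, we instead let the upper end continue upward and contract to \(\q^+\). Let \(D\) be an object of \(\W(Q)\). Once the upper end is above height \(\delta\) and the lower end is close enough to \(\q\), neither wrapping meets the boundary of \(OD\) again. So both functors induce isomorphisms on \(H^*\Hom(O\Sigma_i,OD)\). In the third category this group is \(H^*\Hom(\Sigma_i,D)\), by (W4). This proves the claim.

Put \(F_0=F\), and suppose that \(F_{i-1}\in\M_{\g_{i-1}}\) has \(mF_{i-1}\cong\nu_{i-1}\). By the Yoneda lemma,
\[\Hom(K_i,F_{i-1})=F_{i-1}(O\Sigma_i)=\Hom(h_{\Sigma_i},\nu_{i-1}).\]
So the morphism defining \(\nu_i\) lifts to a morphism \(K_i[d_i]\to F_{i-1}\). Its cone \(F_i\in\M_{\g_i}\) satisfies
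\[mF_i\cong\nu_i,\qquad\ell_\emptyset F_i=0,\qquad\overline F_i\cong\overline F.\]
At the end \(mF_r=0\), so \(F_r\) vanishes on the linking disks of \(\q\). It is therefore a brane on \(\Lambda_1\cup\cdots\cup\Lambda_r\), of rank one on each component.
\end{proof}

\subsection{Proof of the main theorem}

\begin{thm}\label{main theorem}
Let \(X\) be a graded Weinstein manifold of dimension at least four, and let \(Y=\partial_\infty X\). The functor
\[\Phi:\V(Y)\to\Ptop\]
is a Morita equivalence. Every object of \(\Ptop\) is a summand of the image of an augmentation of a link of Legendrian spheres.
\end{thm}

\begin{proof}
By Theorem \ref{thm morphisms}, \(\Phi\) is fully faithful, so it remains to prove the last sentence. Let \(E\in\Ptop\). By Lemmas \ref{lem page}(1) and \ref{lem lift}, \(E\) is a summand of \(\overline F\) for a microfinite \(F\in\M_\p\) with \(\ell_\emptyset F=0\). Regard \(F\) as an object of \(\M_\q\). Then \(mF\) is finite on the cocores of \(P\), and zero on those of the new handles. By (W3) it is proper, and by Proposition \ref{prop spheres} it is split-generated by spheres. Hence \(m(F\oplus F[1])\) is a finite iterated cone of spheres. Apply Proposition \ref{prop peel} to \(F\oplus F[1]\).
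\end{proof}

\section{Mirror symmetry and fillings}\label{section applications}

In this section \(\F\) has characteristic zero. Let \(U\) be a smooth variety, with a smooth compactification \(\overline U\) and boundary \(\Delta\). The category \(\Perf(\widehat U_\infty)\) is obtained from perfect complexes on the formal completion of \(\overline U\) along \(\Delta\), by taking the quotient by complexes supported on \(\Delta\) and passing to the idempotent completion. Efimov proves that it is the category which his construction assigns to \(\Perf(U)\) \cite[Theorem 1.2 and Section 4]{Efimov}. Since \(\Perf(U)\) is equivalent to its opposite, Theorem \ref{main theorem} gives:

\begin{cor}\label{cor HMS}
If \(\W(X)\) is Morita equivalent to \(\Perf(U)\), then \(\V(Y)\) is Morita equivalent to \(\Perf(\widehat U_\infty)\).
\end{cor}

For example, this applies to \(Y=S^*T^n\) and \(U=\mathbb G_m^n\), by Abouzaid's computation of the wrapped Fukaya category of a cotangent bundle \cite{Abouzaid}.

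Now let \(L\subset X\) be a Lagrangian, and let the link \(\Lambda\) be a small positive pushoff of its boundary. The module \(h_L\in\M_\Lambda\) is proper, because the boundary of \(L\) wraps directly into \(\Lambda\). Its restriction to \(\mathcal A_\Lambda\) is the \emph{brane induced by \(L\)}.

\begin{cor}\label{cor fillable}
The branes induced by Lagrangians split-generate exactly the algebraizable objects. For \(n\geq3\), there is an augmented link of Legendrian spheres in \(S^*T^n\) which they do not split-generate.
\end{cor}

By \cite[Theorem 1.1]{GGV}, the algebraizable objects form the split closure of the Rabinowitz Fukaya category. With our variance, this is the category of \(X\) with the opposite Liouville form.

\begin{proof}
As an object of \(\M_\Lambda\), the brane induced by \(L\) is the fiber of \(h_L\to\ell_\emptyset h_L\). Since \(h_L\) is proper, \(\Phi\) sends it to a shift of the image of \(\ell_\emptyset h_L=\W(L,-)\). This proves the first statement.

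For the second, it suffices by Theorem \ref{main theorem} to find a non-algebraizable object of \(\Perf(\widehat U_\infty)\) for \(U=\mathbb G_m^n\). Such objects on the affine plane were found in \cite[Section 8]{Efimov}, also by using transcendental power series. Take \(\overline U=(\mathbb P^1)^n\). Choose invertible series \(a_2,\dots,a_n\in\F[[t]]\) such that \(t,a_2,\dots,a_n\) are algebraically independent. Let \(E\) be the structure sheaf of the formal arc \((t,a_2(t),\dots,a_n(t))\). Morphisms in \(\Perf(\widehat U_\infty)\) are obtained by allowing poles along \(\Delta\). Hence \(M=\Hom(\mathcal O,E)\) is \(\F((t))\), concentrated in degree zero, and the ring \(H^0\End(E)=\F((t))\) is commutative.

Put \(A=\mathcal O(U)\) and \(R=\End(\mathcal O)\). The cone \(\overline R\) of \(A\to R\) has cohomology only in degree \(n-1\) \cite[Section 7]{Efimov}, and its left and right \(A\)-module structures agree. If \(E\) were algebraizable, we would have \(\End(E)=\End_R(M)\). The bar resolution relative to \(A\) gives \(\End_R(M)\) a complete filtration with graded pieces
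\[\Hom_A(\overline R^{\otimes_A s}\otimes_AM,M)[-s],\qquad s\geq0.\]
By algebraic independence, \(M\) is a vector space over the fraction field of \(A\). So there are no higher Tor or Ext groups, and the \(s\)-th piece is concentrated in degree \(s(2-n)\). As \(n\geq3\), we get \(H^0\End_R(M)=\End_A(M)\). This ring is not commutative, since \(M\) has dimension greater than one over the fraction field. This is a contradiction.
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}

\bibitem{Abouzaid} M. Abouzaid, \emph{A cotangent fibre generates the Fukaya category}, Adv. Math. 228 (2011), 894--939.

\bibitem{AE} J. Asplund and T. Ekholm, \emph{Chekanov-Eliashberg dg-algebras for singular Legendrians}, J. Symplectic Geom. 20 (2022); arXiv:2102.04858.

\bibitem{BC} F. Bourgeois and B. Chantraine, \emph{Bilinearized Legendrian contact homology and the augmentation category}, J. Symplectic Geom. 12 (2014), 553--583.

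\bibitem{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.

\bibitem{Efimov} A. I. Efimov, \emph{Categorical formal punctured neighborhood of infinity, I}, arXiv:1711.00756.

\bibitem{EL} T. Ekholm and Y. Lekili, \emph{Duality between Lagrangian and Legendrian invariants}, Geom. Topol. 27 (2023), 2049--2179.

\bibitem{GGV} S. Ganatra, Y. Gao and S. Venkatesh, \emph{Rabinowitz Fukaya categories and the categorical formal punctured neighborhood of infinity}, arXiv:2212.14863.

\bibitem{GPS} S. Ganatra, J. Pardon and V. Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024), 499--635.

\bibitem{Gao} Y. Gao, \emph{Fukaya A-infinity structure near infinity and the categorical formal completion}, arXiv:2409.14966.

\bibitem{GP} E. Giroux and J. Pardon, \emph{Existence of Lefschetz fibrations on Stein and Weinstein domains}, Geom. Topol. 21 (2017), 963--997.

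\bibitem{Kuo} C. Kuo, \emph{Wrapped sheaves}, Adv. Math. 415 (2023), Paper No. 108882.

\bibitem{KS} T. Kuwagaki and V. Shende, \emph{Adjoints, wrapping, and morphisms at infinity}, preprint, 2023.

\bibitem{Legout} N. Legout, \emph{\(A_\infty\)-category of Lagrangian cobordisms in the symplectization of \(P\times\R\)}, Quantum Topol. 14 (2023).

\bibitem{Liu} H. Liu, \emph{Partially wrapped contact Fukaya categories of 1-jet spaces}, arXiv:2611.01689.

\bibitem{Neeman} A. Neeman, \emph{The Grothendieck duality theorem via Bousfield's techniques and Brown representability}, J. Amer. Math. Soc. 9 (1996), 205--236.

\bibitem{NRSSZ} L. Ng, D. Rutherford, V. Shende, S. Sivek and E. Zaslow, \emph{Augmentations are sheaves}, Geom. Topol. 24 (2020), 2149--2286.

\bibitem{Seidel} P. Seidel, \emph{Fukaya categories and Picard-Lefschetz theory}, European Mathematical Society, 2008.

\end{thebibliography}
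\end{document}
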